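\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\proof}{\noindent{\it Proof:}\\}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large{\sc On the properness of embedded minimal hypersurfaces\\[1mm] of finite topology}}\\[1cm]
{\small\bf Abstract}\\[0.4cm]
\begin{minipage}{12cm}
{\small
We prove that a complete embedded minimal hypersurface of $\R^4$ with bounded curvature
and finite second Betti number is proper. This settles the Calabi--Yau properness problem
in $\R^4$ for hypersurfaces of finite topology and bounded curvature.
In $\R^5$ and $\R^6$ we obtain properness under a slow decay of the curvature.
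We then show that such a hypersurface of $\R^4$ has finite total curvature as soon as it lies
in a half-space, or misses another properly embedded minimal hypersurface.
In that case it is a hyperplane or a catenoid if its second Betti number is at most one.}
\end{minipage}
\end{center}
\vspace{0.8cm}

\noindent{\bf\large Introduction}\\[0.3cm]
Let $M$ be a connected $n$-manifold without boundary and let $X:M\to\R^{n+1}$ be a complete
minimal immersion with second fundamental form $A$. We call $M$ {\it embedded} if $X$ is injective,
and {\it proper} if compact sets have compact preimages. The embedded Calabi--Yau problem asks
when the first property implies the second.

For $n=2$, Colding and Minicozzi \cite{cm} proved that embedded surfaces of finite topology are proper.
Earlier, Rosenberg \cite{rosenberg} had proved properness for embedded surfaces of bounded curvature
(see also \cite{bjo}). In that case a non-proper surface would accumulate on a plane and lie on one side
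of it. This is excluded by the half-space theorem of Xavier \cite{xavier}.
Without embeddedness there are even bounded complete examples, due to Nadirashvili \cite{nadirashvili}
for $n=2$ and to M\o ller \cite{moller} for $n\geq 3$.

Aryan and McWeeney \cite{am} studied embedded hypersurfaces of bounded curvature for $n\geq 3$.
They showed that these are unbounded, and for $3\leq n\leq 5$ they proved a chord--arc estimate for
minimal disks. They also showed that the properness conjecture fails for infinite topology.
The properness of general hypersurfaces of bounded curvature is left open in their paper. As they
point out, one obstacle is that the half-space theorem is false for $n\geq 3$: the catenoid of $\R^4$
lies in a slab.

In this paper we answer the question in $\R^4$ for all hypersurfaces of finite topology.
In fact the only topological condition we need is
\begin{equation}\label{betti}
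b_{n-1}(M):=\dim H_{n-1}(M;\R)<\infty \; .
\end{equation}
We treat the dimensions $n=3,4,5$ together, under the curvature condition
\begin{equation}\label{curv}
|A|\leq C\,(1+|X|)^{-\alpha}\quad\mbox{with}\quad \alpha:=\frac{n-3}{n-2}\; .
\end{equation}
For $n=3$ this says exactly that the curvature is bounded. For $n=4$ and $n=5$ it asks for decay of order
$\frac12$ and $\frac23$, so in these two dimensions our answer is only partial.
No assumption is made on the volume growth, on the index, or on the topology of the
intersections of $M$ with balls.

The half-space theorem is replaced by the following argument. Close to a limit hyperplane, $M$ consists
of infinitely many graphs, whose domains have holes. A barrier shows that the holes of a low graph cannot
meet all large spheres. For $n=3$ this reflects the classical fact that an infinite tube of fixed radius in $\R^3$
is not thin at infinity in the sense of Wiener. Hence the graphs contain large closed hypersurfaces, and
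these generate too much homology.

In Section 1 we describe $M$ near a limit hyperplane. This part follows the two-dimensional arguments of
Rosenberg \cite{rosenberg} and of Meeks and Rosenberg \cite[Section 1]{mr}.
In Section 2 we construct the barrier. In Section 3 we prove properness (see Theorem \ref{t_proper}).
In Section 4 we use the same barrier to classify the hypersurfaces of our class
which lie in a half-space of $\R^4$ (see Theorem \ref{t_half} and Corollaries \ref{c_small} and \ref{c_strong}).

\section{Limit hyperplanes and graph representation}

We write points of $\R^{n+1}$ as $(x,z)$ with $x\in\R^n$ and $z\in\R$, and we identify an embedded
hypersurface with its image. On $M$ the function $z$ is harmonic with $|\nabla^2z|\leq|A|$, and
$|x|^2$ is subharmonic.

We use the stable Bernstein theorem: {\it For $n=3,4,5$ every complete, connected, two-sided, stable
minimal immersion $L^n\to\R^{n+1}$ is a hyperplane.} It is due to Chodosh and Li \cite{cl} for $n=3$,
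to Chodosh, Li, Minter and Stryker \cite{clms} for $n=4$ and to Mazet \cite{mazet} for $n=5$.

\begin{definition}\rm
A point $p\in\R^{n+1}$ is a {\it limit point} of $M$ if $X(p_i)\to p$ for some sequence
$p_i$ which leaves every compact subset of $M$.
\end{definition}

The limit points form a closed set. It is empty if and only if $M$ is proper.

\begin{lemma}\label{l_limit}
Let $3\leq n\leq 5$ and let $M$ be complete, embedded and minimal with bounded curvature.
If $M$ is not proper, then after a rigid motion there is some $h\in(0,\infty]$ such that $M$ is properly
embedded in $\{0<z<h\}$ and every point of $\{z=0\}$ is a limit point.
\end{lemma}

\proof
1.) Let $p=\lim X(p_i)$ be a limit point. We may assume that the intrinsic distance between $p_i$ and
$p_{i+1}$ tends to infinity, also along every subsequence. Since $A$ is bounded, a subsequence of
the pointed immersions $(M,p_i)$ converges smoothly to a complete, connected minimal immersion
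$Y:L\to\R^{n+1}$ through $p$. This means that for each compact domain $D\subset L$ and large $i$ there
are embeddings $\Phi_i:D\to M$, with images at bounded distance from $p_i$, such that
$$ X\circ\Phi_i=Y+f_i \; , $$
where the normal fields $f_i$ tend to zero smoothly.

For large $i$ the sets $\Phi_i(D)$ and $\Phi_{i+1}(D)$ are disjoint. As $X$ is injective,
$f_i-f_{i+1}$ has no zero in $D$. In particular $L$ is two-sided. The positive function $|f_i-f_{i+1}|$
solves a linear elliptic equation whose coefficients converge to those of the Jacobi equation
$$ \triangle\psi+|A_L|^2\psi=0 \; . $$
We normalise it at a base point and let $D$ exhaust $L$. The Harnack inequality then gives a positive
solution $\psi$ on $L$. Hence $L$ is stable (see \cite{fcs}), and so it is a hyperplane.
All its points are limit points.

\medskip\noindent
2.) We claim $M\cap L=\emptyset$. Since $M$ is not proper, it is not a hyperplane. If $M$ met $L$,
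then by the maximum principle it would contain a compact arc with end points on opposite sides of $L$.
For a large ball $D\subset L$ this arc would meet $X(\Phi_i(D))$ for all large $i$.
But $\Phi_i(D)$ leaves every compact subset of $M$, which contradicts the injectivity of $X$.

\medskip\noindent
3.) The set of limit points is therefore a union of hyperplanes which lie in the closure of $M$ and do
not meet $M$. The connected set $M$ lies on one side of each of them, so they are parallel.
The component of their complement which contains $M$ is an open slab or half-space without limit points.
This proves the lemma. \qed

From now on we put
$$ \vr(x):=(1+|x|)^\alpha \quad\mbox{and}\quad \ve:=\frac{1}{100}\; . $$
Rigid motions preserve condition (\ref{curv}) up to the constant. Since $\alpha<1$, a
sufficiently large dilation then gives
\begin{equation}\label{curv1}
|A|\leq \frac{1}{\vr(x)}\quad\mbox{on}\;\; M\; .
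\end{equation}

\begin{lemma}\label{l_graph}
Let $M$ be complete, embedded and minimal with (\ref{curv1}). Let $U\subset\{z<\ve\vr(x)\}$ be a simply
connected domain which meets each vertical line in an interval or not at all. Let $\Sigma$ be a component of
$M\cap U$ which is properly embedded in $U$. Assume that $z>0$ on the intrinsic ball of $M$ of radius
$\vr(x)/2$ about each point $(x,z)\in\Sigma$.

Then $\Sigma$ is the graph of a smooth function $u$ over a domain $\Omega\subset\R^n$, and
\begin{equation}\label{pde}
|\nabla u|\leq\frac14 \quad,\quad \mbox{\rm div}\,\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0
\quad\mbox{in}\;\;\Omega\; .
\end{equation}
\end{lemma}

\proof
Let $p=(x,z)\in\Sigma$ and $\vr=\vr(x)$. Because of $\vr\leq 1+|x|$ we have $|A|\leq 2/\vr$ on the
intrinsic ball of radius $\vr/2$ about $p$. If $\nabla z(p)\neq 0$, we follow the geodesic from $p$ in the direction
$-\nabla z(p)$ up to the length $\vr/10$. Taylor's formula yields
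$$ 0<\ve\vr-\frac{\vr}{10}\,|\nabla z(p)|+\frac{\vr}{100}\; . $$
Thus $|\nabla z|\leq\frac15$ on $\Sigma$, and $\Sigma$ is locally a graph of slope at most $\frac14$.
We orient it by the upward normal.

As $U$ is simply connected, $\Sigma$ divides $U$ into two components, and the normal always points into
the same one. A vertical line meets $\Sigma$ transversally, in a set which is discrete and closed in $U$.
When we move upwards, each crossing leads from the first component into the second.
So there is at most one crossing, and $\Sigma$ is a graph. \qed

\section{A barrier along a chain of holes}

We read (\ref{pde}) as a linear equation $\mathcal Lu=0$ with
\begin{equation}\label{operator}
\mathcal L:=\mbox{div}(a\nabla\,\cdot\,)\quad,\quad
a:=(1+|\nabla u|^2)^{-1/2}\;\;\mbox{in}\;\Omega\quad,\quad a:=1\;\;\mbox{in}\;\R^n\setminus\Omega\; .
\end{equation}
Let more generally $n\geq 3$ and let $a:\R^n\to[\frac12,1]$ be measurable. By Littman, Stampacchia and
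Weinberger \cite{lsw}, the operator $\mathcal L$ has a Green function $G$ on $\R^n$ with
\begin{equation}\label{green}
C_n^{-1}|x-y|^{2-n}\leq G(x,y)\leq C_n|x-y|^{2-n}\; .
\end{equation}
For bounded $f$ with compact support, $\int G(\cdot,y)f(y)\,dy$ is a continuous weak solution of
$-\mathcal Lw=f$.

We shall use the maximum principle in the following form. Let $v$ be continuous on the closure of an
open set $O$, with $\mathcal Lv=0$ in $O$, $v\geq 0$ on $\partial O$ and $\liminf v\geq 0$ at infinity.
Then $v\geq 0$ in $O$. To see this, test the equation with the compactly supported
function $\min(v+t,0)$ for $t>0$.

\begin{lemma}\label{l_barrier}
There is a constant $c_0=c_0(n)>0$ with the following property. Let $R\geq 10$ and $s:=R^\alpha$, and let
$K\subset\R^n$ be a set which meets every sphere $\{|x|=r\}$ with $r\geq R$.
Then there are finitely many closed balls $B_j$ of radius $\ve s/4$ with centres in $K\cap\{|x|\geq R\}$,
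and a continuous function $w\geq 0$ tending to zero at infinity, such that
$$ \mathcal Lw=0\;\;\mbox{outside}\;\bigcup B_j\quad,\quad w\leq\vr\;\;\mbox{in}\;\R^n\quad,\quad
w\geq c_0\;\;\mbox{for}\;|x|\leq R/2\; . $$
\end{lemma}

\proof
In this proof $C$ and the constants implied by $\approx$ depend only on $n$.
Put $J:=R^2$ if $n=3$ and $J:=R/s$ if $n\geq 4$. For each integer $0\leq j\leq J$ choose $y_j\in K$ with
$|y_j|=R+js$. Let $B_j$ be the closed ball of radius $\ve s/4$ about $y_j$, and let $g_j(x)$ be the mean
value of $G(x,\cdot)$ over $B_j$. By (\ref{green}) we have
$$ g_j(x)\approx(s+|x-y_j|)^{2-n}\; . $$
The sum $g:=\sum g_j$ is continuous, tends to zero at infinity and solves $\mathcal Lg=0$ outside the balls.
With $t:=(|x|-R)/s$ we have $|x-y_j|\geq s|j-t|$. Hence for all $x\in\R^n$
$$ g(x)\leq Cs^{2-n}\sum_{0\leq j\leq J}(1+|j-t|)^{2-n}\leq
\begin{cases} C\log R & \mbox{if } n=3\; ,\\ Cs^{2-n} & \mbox{if } n\geq 4\; .\end{cases} $$
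For $|x|\leq R/2$ we have $s+|x-y_j|\approx R+js$ and therefore
$$ g(x)\approx\sum_{0\leq j\leq J}(R+js)^{2-n}\approx
\begin{cases} \log R & \mbox{if } n=3\; ,\\ s^{-1}R^{3-n} & \mbox{if } n\geq 4\; .\end{cases} $$
Let $\tilde w:=g/\log R$ if $n=3$ and $\tilde w:=s^{n-1}g$ if $n\geq 4$. The choice of $\alpha$ gives
$s^{n-2}=R^{n-3}$. In both cases we obtain $\tilde w\approx 1$ for $|x|\leq R/2$, and $\tilde w\leq Cs$ everywhere.
Now $\vr\geq 1$ in $\R^n$ and $\vr\geq s/2$ for $|x|\geq R/2$. Thus $\tilde w\leq C\vr$, and
$w:=\tilde w/C$ has the required properties. \qed

\noindent{\it Remark:} For $n=3$ the holes in a single dyadic annulus are only known to contribute an amount of
order $1/\log R$ to $w(0)$. For this reason the chain runs from the radius $R$ beyond the radius $R^2$.

\section{The properness theorem}

We need one fact from topology. Let $S_1,\dots,S_k$ be disjoint closed oriented hypersurfaces of an oriented
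noncompact $n$-manifold $M$, and suppose that $\sum c_i[S_i]=0$ in $H_{n-1}(M;\R)$. Then there is a locally
constant function $\varphi$ on $M\setminus\bigcup S_i$ which vanishes outside a compact set and jumps by $c_i$
across $S_i$. It is the multiplicity of a finite chain with boundary $\sum c_iS_i$, in a triangulation adapted
to the $S_i$. We call $\varphi$ the {\it multiplicity} of the relation.

\begin{theorem}[Properness]\label{t_proper}
Assumptions:
\begin{itemize}
\item[a)] Let $n\in\{3,4,5\}$ and let $M\subset\R^{n+1}$ be a complete, connected, embedded minimal hypersurface.
\item[b)] Let $b_{n-1}(M)$ be finite.
\item[c)] For $n=3$ let $|A|$ be bounded. For $n=4,5$ let (\ref{curv}) hold.
\end{itemize}
Then $M$ is proper.
\end{theorem}

\proof
Suppose that $M$ is not proper. We place it as in Lemma \ref{l_limit} and dilate it so that (\ref{curv1})
holds. Being properly embedded in $\{0<z<h\}$, it is orientable.

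\medskip\noindent
1.) We call the components of $M\cap U$ {\it sheets}, where
$$ U:=\{(x,z)\, :\, 0<z<\min(\ve\vr(x),h)\}\; . $$
By Lemma \ref{l_graph} each sheet is the graph of a function $u:\Omega\to\R$ with (\ref{pde}).
We claim that $u-\ve\vr$ tends to zero at every point $x_*\in\partial\Omega$.

Otherwise there are points $x_k\to x_*$ in $\Omega$ and some $\delta>0$ with $u(x_k)\leq\ve\vr(x_k)-\delta$.
The hypersurface $M$ is complete with bounded curvature, and its slope at $(x_k,u(x_k))$ is at most $\frac14$.
So a neighbourhood of this point in $M$ is a graph of slope at most $1$ over a ball about $x_k$ whose radius does not
depend on $k$. If we decrease this radius in dependence on $\delta$, the graph stays below $\ve\vr$.
As a part of $M$ it also lies in $\{0<z<h\}$. Hence it belongs to the sheet. For large $k$ this gives
$x_*\in\Omega$, a contradiction.

We extend $u$ by $\ve\vr$ outside $\Omega$. Then $u-\ve\vr$ is Lipschitz on $\R^n$ with constant at most $1$.

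\medskip\noindent
2.) The origin is a limit point. The local graphs just described, taken at points of $M$ which converge to the origin,
meet the $z$-axis at positive heights tending to zero. Each sheet meets this axis at most once.
We thus find distinct sheets with functions $u_i:\Omega_i\to\R$, $i\in\mathbb N$, such that $0\in\Omega_i$ and
\begin{equation}\label{low}
\frac{\ve c_0}{2}>u_1(0)>u_2(0)>\dots
\end{equation}
Let $i>1$. At a point of $\Omega_1$ where the extended function $u_i$ equals $u_1$ we would have $u_i<\ve\vr$,
so the two sheets would intersect. As $\Omega_1$ is connected, it follows that $u_i<u_1$ in $\Omega_1$. Therefore
\begin{equation}\label{nested}
\Omega_1\subset\Omega_i\quad\mbox{for all}\;\; i\; .
\end{equation}

\noindent
3.) We claim that $\Omega_1$ contains spheres $\{|x|=r\}$ with arbitrarily large $r$.
If not, Lemma \ref{l_barrier} applies for some $R$ to the set $K:=\R^n\setminus\Omega_1$ and to the
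operator (\ref{operator}) formed with $u_1$. The function $u_1-\ve\vr$ vanishes at the centre of $B_j$,
and $\vr\geq s/2$ on $B_j$. Hence
$$ u_1\geq\ve\vr-\frac{\ve s}{4}\geq\frac{\ve}{2}\,\vr\geq\frac{\ve}{2}\,w\quad\mbox{on}\;\; B_j\; . $$
On $K$ we also have $u_1=\ve\vr\geq\frac{\ve}{2}w$. In $\Omega_1\setminus\bigcup B_j$ both functions solve
$\mathcal Lv=0$. Moreover $u_1>0$, while $w$ tends to zero at infinity. The maximum principle gives
$u_1(0)\geq\frac{\ve}{2}w(0)\geq\frac{\ve}{2}c_0$, which contradicts (\ref{low}).

\medskip\noindent
4.) Let $k\in\mathbb N$. Since $M$ is connected, the points $q_i:=(0,u_i(0))$, $i=1,\dots,k$, lie in a compact
connected subset $\Gamma$ of $M$. By 3.) we can choose $r$ so large that $\Gamma\subset\{|x|<r\}$, and such that
$\{|x|=r\}\subset\Omega_1$. Because of (\ref{nested}), the sets
$$ S_i:=\{(x,u_i(x))\, :\, |x|=r\}\quad,\quad i=1,\dots,k $$
are disjoint embedded spheres in $M$. We orient each of them as the boundary of its inner side, where $|x|<r$.

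Let $\sum c_i[S_i]=0$ be a relation with multiplicity $\varphi$. On a relatively compact component of
$M\setminus\bigcup S_i$ the subharmonic function $|x|^2$ is at most $r^2$. Hence $\varphi$ vanishes
on the outer side of each $S_i$, and it equals $c_i$ on the inner side.
Now join the origin to $\{|x|=r\}$ by a path in $\Omega_i$, stop it at its first contact with this sphere,
and lift it to the sheet. The lifted path connects $q_i$ to the inner side of $S_i$ within $\{|x|<r\}$.
Therefore $c_i=\varphi(q_i)$. As $\varphi$ is constant on $\Gamma$, we get $c_1=\dots=c_k$.

The classes $[S_i]$ thus span a space of dimension at least $k-1$. Since $k$ was arbitrary,
this contradicts assumption b). \qed

\noindent{\it Remarks:}
\begin{itemize}
\item[1.)] Assumption b) holds if $M$ is the interior of a compact manifold with boundary, or more generally
if it has the homotopy type of a finite complex. The other Betti numbers are allowed to be infinite.
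\item[2.)] Embeddedness cannot be omitted. Andrade \cite{andrade} found a complete, non-proper minimal
immersion $\R^2\to\R^3$ of bounded curvature. Its product with a line is such an immersion $\R^3\to\R^4$.
\item[3.)] The bound $n\leq 5$ is used only in Lemma \ref{l_limit}. Under (\ref{betti}) and (\ref{curv}) the theorem holds
in every dimension $n\geq 3$ in which the stable Bernstein theorem is true.
\end{itemize}

\section{Hypersurfaces in a half-space of $\R^4$}

In this section let $n=3$, so that $\vr\equiv 1$. Following Schoen \cite{schoen}, we call an end
{\it regular} if, outside a compact set and in suitable coordinates, it is the graph over the exterior of a ball
of a function
\begin{equation}\label{expansion}
u(x)=a_0+\frac{a_1}{|x|}+\frac{\langle a_2,x\rangle}{|x|^3}+O(|x|^{-3})\; .
\end{equation}

\begin{theorem}[Half-space theorem]\label{t_half}
Assumptions:
\begin{itemize}
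\item[a)] Let $M\subset\R^4$ be a complete, connected, embedded minimal hypersurface with bounded curvature
and $b_2(M)<\infty$.
\item[b)] Let the function $z$ be bounded below on $M$.
\end{itemize}
Then $M$ is proper and has at most $b_2(M)+1$ ends. Each end is regular and asymptotic to a horizontal
hyperplane. In particular $M$ lies in a slab, and $\int_M|A|^3<\infty$.
\end{theorem}

\proof
By Theorem \ref{t_proper} the hypersurface is proper, and hence orientable. We may assume $|A|\leq 1$.

\medskip\noindent
1.) Let $R_0$ be a large regular value of $|X|$ and let $E_1,\dots,E_k$ be the components of $M\cap\{|X|>R_0\}$.
They are unbounded since $|X|^2$ is subharmonic. The multiplicity of a relation $\sum c_i[\partial E_i]=0$
therefore vanishes on all $E_i$. So $c_i=c_j$ whenever $E_i$ and $E_j$ border the same component of
$M\cap\{|X|<R_0\}$. As $M$ is connected, all $c_i$ agree, and $k\leq b_2(M)+1$.
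We choose $R_0$ with $k$ maximal. Then each $E_i$ has exactly one end. Let $E$ be one of them.

\medskip\noindent
2.) We claim that the lower limit $m$ of $z$ at infinity in $E$ is finite. On a three-dimensional
minimal hypersurface with unit normal $N$ we have
$$ \triangle|X|^{-1}=-3\,|X|^{-5}\langle X,N\rangle^2\leq 0\; . $$
If $m=\infty$, then for $t>0$ the superharmonic function $|X|^{-1}+t(z-\inf_Mz)$ attains its minimum over
$\overline E$ on $\partial E$. It is thus at least $R_0^{-1}$. For $t\to 0$ we get $|X|\leq R_0$ in $E$, which is absurd.

After a vertical translation we may assume that $0<m<\ve c_0/8$. By Sard's theorem we can also arrange
that $\ve$ is a regular value of $z$ on $M$.

\medskip\noindent
3.) Choose $R_1$ so large that $\partial E\subset\{|x|<R_1-1\}$ and that $z>0$ on $E\cap\{|x|>R_1-1\}$.
Let $C_3$ be the constant in (\ref{green}). Since $M$ is proper, there is a point $p_0=(x_0,z_0)\in E$ with
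$$ z_0<\min\Big(\ve,\frac{\ve c_0}{4}\Big)\quad\mbox{and}\quad |x_0|>\max\Big(R_1,\frac{2C_3^2R_1}{c_0}\Big)\; . $$
The domain $U:=\{|x|>R_1\, ,\, z<\ve\}$ is simply connected. The component $\Sigma$ of $M\cap U$ through $p_0$
lies in $E$. By Lemma \ref{l_graph} it is the graph of a function $u:\Omega\to(0,\ve)$.
Since $\Sigma$ is closed in $U$, we have $u\to\ve$ at the boundary points of $\Omega$ with $|x|>R_1$.

We claim that $\Omega$ contains arbitrarily large spheres about the origin. Otherwise let $w$ be the barrier
of Lemma \ref{l_barrier} for $K:=\R^3\setminus\Omega$ and a large $R>2|x_0|+2$, and put
$$ v:=\frac{\ve}{2}\Big(w-C_3R_1\,G(\cdot,0)\Big)\; . $$
On $\{|x|=R_1\}$ we have $v\leq 0$. On the balls $B_j$ and on the rest of $\partial\Omega$ we have $v\leq u$,
exactly as in part 3.) of the proof of Theorem \ref{t_proper}. The maximum principle yields
$$ z_0=u(x_0)\geq\frac{\ve}{2}\Big(c_0-\frac{C_3^2R_1}{|x_0|}\Big)\geq\frac{\ve c_0}{4}\; , $$
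a contradiction.

\medskip\noindent
4.) Let $r_1<r_2<\dots\to\infty$ be radii of spheres in $\Omega$. Suppose that the shell $\{r_i<|x|<r_{i+1}\}$
is not contained in $\Omega$. Then the part of $\partial\Sigma$ over this shell is a nonempty compact subset of
$M\cap\{z=\ve\}$. It is open in this level set because $\ve$ is a regular value.
So the level set has a compact component lying over the shell.

Distinct compact components of the level set are linearly independent in $H_2(M;\R)$.
Indeed, the multiplicity of a nontrivial relation would be nonzero on a relatively compact open set with
boundary in $\{z=\ve\}$. The harmonic function $z$ would equal $\ve$ on that set, which is impossible
for a regular value. Hence all but finitely many shells lie in $\Omega$, and $\Omega$ contains the exterior of a ball.
As $E$ has only one end, it agrees with the graph of $u$ outside a compact set.

\medskip\noindent
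5.) Let $\chi$ be a smooth function with support in this exterior domain which equals $1$ near infinity.
Then $f:=-\mathcal L(\chi u)$ is smooth with compact support. The function
$\chi u-\int G(\cdot,y)f(y)\,dy$ is a bounded entire solution of $\mathcal Lv=0$. By Moser's Harnack
inequality it is a constant $a_0$ (see \cite[Chapter 8]{gt}). Thus $u-a_0=O(|x|^{-1})$.
Since $|\nabla u|\leq\frac14$, the interior estimates for (\ref{pde}) give $\nabla u=O(|x|^{-2})$ and
$\nabla^2u=O(|x|^{-3})$. Therefore $\int_E|A|^3<\infty$. Moreover, the Euclidean Laplacian of $u$ equals
$$ \frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}=O(|x|^{-7})\; . $$
Writing $\chi(u-a_0)$ as the Newtonian potential of its Laplacian and expanding the kernel,
we obtain (\ref{expansion}). \qed

\begin{corollary}\label{c_small}
Let $M$ be as in Theorem \ref{t_half}. If $b_2(M)=0$, or if $M$ has only one end, then $M$ is a hyperplane.
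If $b_2(M)=1$, then $M$ is a catenoid.
\end{corollary}

\proof
If there is only one end, then $z$ has a limit at infinity, and so it is constant by the maximum principle.
This includes the case $b_2(M)=0$. If $b_2(M)=1$, then $M$ is not a hyperplane and hence has exactly two ends.
By Schoen's theorem \cite[Theorem 3]{schoen}, a complete, connected minimal hypersurface
with exactly two ends, both regular, is a catenoid. \qed

The last result corresponds to the strong half-space theorem of Hoffman and Meeks \cite{hm}.
As in their proof, we minimise area between the two hypersurfaces.

\begin{corollary}\label{c_strong}
Let $M$ satisfy assumption a) of Theorem \ref{t_half}, and suppose that it is disjoint from some
properly embedded minimal hypersurface $M'\subset\R^4$. Then, after a rotation, the conclusions of Theorem \ref{t_half}
and Corollary \ref{c_small} hold.
\end{corollary}

\proof
We have to show that $M$ lies in a half-space. By Theorem \ref{t_proper} it is proper, and we may assume
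that $M'$ is connected. Let $V$ be the component of $\R^4\setminus M$ which does not contain $M'$,
and let $V'$ be the component of $\R^4\setminus M'$ which does not contain $M$.
We minimise the perimeter $P$ in large balls among the sets $F$ with $V\subset F\subset\R^4\setminus V'$
which agree with $V$ outside the ball. In the limit we get a set $F$ which minimises under all compactly supported
variations respecting these two inclusions.

In a sufficiently small ball $B$ about a point of $M$, the set $V$ is perimeter minimising.
Any competitor $\tilde F$ for $F$ in $B$ therefore satisfies
$$ P(\tilde F\cup V,B)\leq P(\tilde F,B)+P(V,B)-P(\tilde F\cap V,B)\leq P(\tilde F,B)\; . $$
So $F$ minimises in $B$ without any constraint. The same argument applies to the complement of $F$ near $M'$.
By the regularity theory for perimeter minimisers in $\R^4$, the nonempty set $\partial F$ is a smooth,
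properly embedded minimal hypersurface.

Let $L$ be a component of $\partial F$. By the maximum principle, $L$ either misses $M\cup M'$ or
coincides with $M$ or $M'$. In each case its compactly supported normal variations to at least one side are admissible.
The second variation for a function $\psi$ is the same as for $|\psi|$, so $L$ is stable.
Hence $L$ is a hyperplane. It does not meet the connected open set $V$, and thus $M=\partial V$ lies in
a closed half-space. \qed

\noindent{\it Remarks:}
\begin{itemize}
\item[1.)] In particular, two disjoint complete embedded minimal hypersurfaces of $\R^4$ which have bounded
curvature and are diffeomorphic to $\R^3$ are parallel hyperplanes.
\item[2.)] Theorem \ref{t_half} is special to $\R^4$. For $n\geq 4$ the product of the three-dimensional
catenoid with $\R^{n-3}$ lies in a slab of $\R^{n+1}$, has bounded curvature, finite topology and one end,
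but infinite total curvature. The hole in each of its sheets meets all large spheres.
So the argument of Section 3 cannot be applied unchanged to bounded curvature in $\R^5$ and $\R^6$,
and we do not settle the properness problem in that case.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{andrade}
P.~Andrade: {\it A wild minimal plane in $\R^3$}. Proc. Amer. Math. Soc. 128, 1451--1457, 2000.
\bibitem{am}
S.~Aryan, A.~D.~McWeeney: {\it On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}.
arXiv:2602.16048.
\bibitem{bjo}
G.~P.~Bessa, L.~P.~Jorge, G.~Oliveira-Filho: {\it Half-space theorems for minimal surfaces with bounded curvature}.
J. Differential Geom. 57, 493--508, 2001.
\bibitem{cl}
O.~Chodosh, C.~Li: {\it Stable minimal hypersurfaces in $\R^4$}. Acta Math. 233, 1--31, 2024.
\bibitem{clms}
O.~Chodosh, C.~Li, P.~Minter, D.~Stryker: {\it Stable minimal hypersurfaces in $\R^5$}. arXiv:2401.01492.
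\bibitem{cm}
T.~H.~Colding, W.~P.~Minicozzi II: {\it The Calabi--Yau conjectures for embedded surfaces}.
Ann. of Math. 167, 211--243, 2008.
\bibitem{fcs}
D.~Fischer-Colbrie, R.~Schoen: {\it The structure of complete stable minimal surfaces in 3-manifolds of
non-negative scalar curvature}. Comm. Pure Appl. Math. 33, 199--211, 1980.
\bibitem{gt}
D.~Gilbarg, N.~S.~Trudinger: {\it Elliptic Partial Differential Equations of Second Order}. Springer, 1983.
\bibitem{hm}
D.~Hoffman, W.~H.~Meeks III: {\it The strong halfspace theorem for minimal surfaces}.
Invent. Math. 101, 373--377, 1990.
\bibitem{lsw}
W.~Littman, G.~Stampacchia, H.~F.~Weinberger: {\it Regular points for elliptic equations with discontinuous
coefficients}. Ann. Scuola Norm. Sup. Pisa (3) 17, 43--77, 1963.
\bibitem{mazet}
L.~Mazet: {\it Stable minimal hypersurfaces in $\R^6$}. arXiv:2405.14676.
\bibitem{mr}
W.~H.~Meeks III, H.~Rosenberg: {\it The uniqueness of the helicoid}. Ann. of Math. 161, 727--758, 2005.
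\bibitem{moller}
N.~M.~M\o ller: {\it Calabi's conjectures for hypersurfaces}. arXiv:2612.41446.
\bibitem{nadirashvili}
N.~Nadirashvili: {\it Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}.
Invent. Math. 126, 457--465, 1996.
\bibitem{rosenberg}
H.~Rosenberg: {\it Intersection of minimal surfaces of bounded curvature}. Bull. Sci. Math. 125, 161--168, 2001.
\bibitem{schoen}
R.~Schoen: {\it Uniqueness, symmetry, and embeddedness of minimal surfaces}.
J. Differential Geom. 18, 791--809, 1983.
\bibitem{xavier}
F.~Xavier: {\it Convex hulls of complete minimal surfaces}. Math. Ann. 269, 179--182, 1984.
\end{thebibliography}
\end{document}
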